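\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\tr}{\mathfrak{t}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\CH}{{\rm CH}}

\begin{document}
\title{Chow Motives of Lattice Polarized K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A K3 surface polarized by ${\rm H}\oplus{\rm E}_8\oplus{\rm E}_8$ is related to a product of two elliptic curves by a Hodge isometry. The Shioda-Inose correspondence induces twice this isometry. We use a cubic fourfold to remove the factor two. We obtain an isomorphism of Chow motives with integer coefficients and, in the absence of complex multiplication, the integral Hodge conjecture for all powers of the surface. With rational coefficients, and granting the recently announced algebraicity of the Kuga-Satake correspondence, we show that the Chow motive of every complex projective K3 surface of Picard rank at least four is of abelian type.
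\end{abstract}

\section{Introduction}

Let ${\rm M}={\rm H}\oplus{\rm E}_8\oplus{\rm E}_8$ and let $(X,i)$ be an ${\rm M}$-polarized complex K3 surface. Clingher and Doran \cite[Theorem 1.1]{CD} attach to it a product of elliptic curves $A=E_1\times E_2$ and two rational maps of degree two,
\begin{equation}\label{SI}
X\ \stackrel{\pi}{\dashrightarrow}\ {\rm Km}(A)\ \stackrel{p}{\dashleftarrow}\ A .
\end{equation}
They show that $\varphi=\pi_*^{-1}p_*$ is a Hodge isometry between the lattices
$$V=H^1(E_1,\Z)\otimes H^1(E_2,\Z),\qquad N=i({\rm M})^\perp\subset H^2(X,\Z).$$
They also prove \cite[Theorem 1.2]{CD} that the Inose surface
\begin{equation}\label{inose}
X(a,b):\qquad y^2=4x^3-3ax-b+\tfrac12\left(z+z^{-1}\right)
\end{equation}
corresponds to the pair $E_1,E_2$ exactly when
\begin{equation}\label{JJ}
a^3={\rm J}(E_1)\,{\rm J}(E_2),\qquad b^2=({\rm J}(E_1)-1)({\rm J}(E_2)-1).
\end{equation}
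Formulas of this kind are now available in Picard rank $17$ \cite{Ku,CD2} and as far down as rank $10$ \cite{Sa,CMW}. This paper concerns the geometric statement (\ref{SI}), which we improve in two directions.

The first concerns integrality. The algebraic cycle defined by (\ref{SI}) acts as $\pi^*p_*=2\varphi$. So the diagram realizes $\varphi$ only by a cycle with denominator two. We show that no denominator is needed. Below, $\h$ denotes the Chow motive and $\LL$ the Lefschetz motive.

\begin{theorem}\label{main1}
Let $(X,i)$ be any ${\rm M}$-polarized K3 surface, with elliptic curves $E_1,E_2$.
\begin{itemize}
\item[(a)] Every Hodge isometry $V\to N$ is induced by an algebraic cycle with integer coefficients on $E_1\times E_2\times X$.
\item[(b)] There is an isomorphism of Chow motives with integer coefficients
$$\h(X)\ \simeq\ \mathbf 1\ \oplus\ \LL^{\oplus18}\ \oplus\ \LL^2\ \oplus\ \left(\h^1(E_1)\otimes\h^1(E_2)\right).$$
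\end{itemize}
\end{theorem}

\begin{cor}\label{cor1}
If neither $E_1$ nor $E_2$ has complex multiplication, then the integral Hodge conjecture holds, in every codimension, for every power $X^n$.
\end{cor}

\noindent Section \ref{partone} proves these statements by means of a second geometric transformation, in which every degree is odd. It passes through a cubic fourfold instead of a Kummer surface. Its components are the Shioda-Katsura map \cite{SK}, the K3 surface of a cubic with two disjoint planes (see \cite{Ha}), and the triple cover of (\ref{inose}) studied by Kuwata and Shioda (see \cite{Sh2}). Voisin and Colliot-Th\'el\`ene have played the degrees two and three against each other in a similar way, for zero-cycles on cubics \cite{V3,CT}.

The second direction concerns the Picard rank ${\rm p}_X$. Shioda-Inose structures exist only for ${\rm p}_X\geq17$ \cite{Mo}. In general, the Kuga-Satake variety ${\rm KS}(X)$ takes the place of $A$. A recent preprint \cite{OAI} proves that the Kuga-Satake embedding of cohomology is algebraic for every projective K3 surface. Diagram (\ref{SI}) gives more than this, since it identifies rational Chow motives. That stronger conclusion is known for ${\rm p}_X\geq 19$ \cite{Pe}, for various families of Picard rank $16$ \cite{Pa,FF,Gu}, and for some families with automorphisms \cite{BL}. The next theorem and its corollary depend on \cite{OAI}, whose result is stated as Theorem \ref{KS} below. Theorem \ref{main1} and Corollary \ref{cor1} do not.

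\begin{theorem}\label{main2}
Let $X$ be a projective K3 surface over an algebraically closed field. Assume that $\NS(X)\otimes\Q$ contains a class of square $2g-2$, with $2\leq g\leq10$ or $g=12$. This is automatic if ${\rm p}_X\geq4$, or if $X$ has a genus-one fibration.
\begin{itemize}
\item[(a)] The rational Chow motive of $X$ is finite-dimensional in the sense of Kimura and O'Sullivan.
\item[(b)] Over $\C$, the Kuga-Satake correspondence identifies the transcendental Chow motive of $X$ with a direct summand of $\h^2({\rm KS}(X)\times{\rm KS}(X))$.
\end{itemize}
\end{theorem}

\begin{cor}\label{cor2}
Let $X$ be as in Theorem \ref{main2}.
\begin{itemize}
\item[(a)] Over $\C$, the subring of $\CH^*(X^n)_\Q$ generated by divisors and diagonals injects into cohomology, for all $n$. So does the subring of $\CH^*(X^{[n]})_\Q$ generated by divisors and Chern classes of the tangent bundle.
\item[(b)] If $X$ is the base change of a surface $X_0$ over a finite field, then $K_m(X_0)\otimes\Q=0$ for all $m>0$.
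\end{itemize}
\end{cor}

\noindent These are the conjectures of Voisin, of Beauville-Voisin and of Parshin for such surfaces. The proof, in Section \ref{parttwo}, combines \cite{OAI} with Voisin's method of spreading cycles \cite{V1}, in the form used by Laterveer \cite{La}, and with Huybrechts' theorem on isogenous K3 surfaces \cite{Hu}. It does not reach all K3 surfaces. Section \ref{final} describes what remains.

\section{Hodge Structures and Motives of ${\rm M}$-polarized K3 Surfaces}

For a smooth complex projective variety $W$ of even dimension, let $T_W$ be the orthogonal complement of the Hodge classes in the middle integral cohomology, taken modulo torsion. We call a map \textbf{integrally algebraic} if it is induced by a cycle with integer coefficients. Such a map between middle cohomology groups preserves the lattices $T_W$, because its transpose preserves Hodge classes. A dominant rational map $f$ of surfaces induces integrally algebraic maps $f^*,f_*$ of these lattices, with $f_*f^*=\deg f$.

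We use three facts about rational Chow motives \cite{Ki}.
\begin{itemize}
\item[(K1)] Finite-dimensionality passes to direct sums and summands. It holds for abelian varieties, and for surfaces rationally dominated by a product of curves.
\item[(K2)] A homologically trivial endomorphism of a finite-dimensional motive is nilpotent.
\item[(K3)] A motive whose cohomology has dimension $r$ and lies in even degrees is finite-dimensional if and only if its $(r+1)$-st exterior power vanishes.
\end{itemize}

Let $(X,i)$ be ${\rm M}$-polarized and let $o\in X$. As ${\rm M}$ is unimodular, $i({\rm M})\subset{\rm Pic}(X)$ has a pair of dual bases $e_k$, $e_k^*$. The cycle
$$\Delta_X-[o\times X]-[X\times o]-\sum_{k=1}^{18}e_k\times e_k^*$$
is a symmetric projector with integer coefficients. It defines a motive $\mathfrak n$ with cohomology $N$, and
\begin{equation}\label{dec}
\h(X)=\mathbf 1\oplus\LL^{\oplus18}\oplus\LL^2\oplus\mathfrak n .
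\end{equation}
Similarly, $\Delta_E-[0\times E]-[E\times0]$ defines the integral motive $\h^1(E)$ of an elliptic curve. The summand $\mathfrak v=\h^1(E_1)\otimes\h^1(E_2)$ of $\h(A)$ has cohomology $V$.

\begin{lem}\label{lift}
A morphism of integral Chow motives $\Gamma\colon\mathfrak v\to\mathfrak n$ which induces an isometry $V\to N$ is an isomorphism.
\end{lem}

\begin{proof}
The transpose $\Gamma^t$ induces the inverse isometry. Hence $\nu=\Gamma^t\Gamma-{\rm id}$ and $\nu'=\Gamma\Gamma^t-{\rm id}$ are homologically trivial. By Shioda's sandwich theorem \cite{Sh1}, $X$ is rationally dominated by ${\rm Km}(A)$, hence by $E_1\times E_2$. So (K1) and (K2) show that suitable powers of $\nu$ and $\nu'$ are torsion.

For a smooth complex projective variety $W$, Bloch's map embeds the torsion of $\CH^2(W)$ into $H^3(W,\Q/\Z)$, compatibly with correspondences. This follows from the Merkurjev-Suslin theorem; see \cite{CSS}. Now ${\rm End}(\mathfrak v)$ is cut out of $\CH^2(A\times A)$ by a projector whose image on integral cohomology is $V\otimes V$, in degree four. The cohomology of $A\times A$ is torsion-free, so this projector kills $H^3(A\times A,\Q/\Z)$. Thus ${\rm End}(\mathfrak v)$ is torsion-free, and the same argument applies to ${\rm End}(\mathfrak n)$. It follows that $\nu$ and $\nu'$ are nilpotent, so $\Gamma^t\Gamma$ and $\Gamma\Gamma^t$ are invertible.
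\end{proof}

\section{A Geometric Transformation of Odd Degree}\label{partone}

\subsection{A Cubic Fourfold}

For $j=1,2$, let $E_j\subset\PP^2$ be defined by the cubic form
$$C_j(q_j)=y_j^2z_j-x_j^3-a_jx_jz_j^2-b_jz_j^3,\qquad q_j=(x_j,y_j,z_j).$$
Put $\Delta_j=4a_j^3+27b_j^2$, so that ${\rm J}(E_j)=4a_j^3/\Delta_j$. Consider the smooth cubic fourfold and the two smooth cubic surfaces
$$Z=\{C_1(q_1)=C_2(q_2)\}\subset\PP^5,\qquad \Sigma_j=\{w_j^3=C_j(q_j)\}\subset\PP^3 .$$
The Shioda-Katsura map is
$$\Sigma_1\times\Sigma_2\dashrightarrow Z,\qquad ([q_1:w_1],[q_2:w_2])\mapsto[w_2q_1:w_1q_2].$$
Since $q_j$ never vanishes on $\Sigma_j$, its base scheme is $\{w_1=w_2=0\}=A$. It therefore gives a morphism
\begin{equation}\label{SKmap}
f\colon{\rm Bl}_A(\Sigma_1\times\Sigma_2)\longrightarrow Z .
\end{equation}
The preimages of a general point $[q_1:q_2]$ are obtained by taking $w_1=w_2$ to be a cube root of $C_1(q_1)$. Hence $\deg f=3$.

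\begin{lem}
The plane $\Pi=\{z_1=z_2=x_1-x_2=0\}$ lies in $Z$, and $Z$ contains a plane $\Pi'$ disjoint from $\Pi$.
\end{lem}

\begin{proof}
Regard an inflectional tangent of $E_j$ as a two-dimensional subspace $L_j\subset\C^3$. Then $C_j|_{L_j}=\ell_j^3$ for a linear form $\ell_j$, and $Z$ contains the plane
$$\{q_1\in L_1,\ q_2\in L_2,\ \ell_1(q_1)=\ell_2(q_2)\}.$$
The choice $L_j=\{z_j=0\}$, $\ell_j=-x_j$ gives $\Pi$. Let $L_j',\ell_j'$ come from another inflection point. The point $L_j\cap L'_j$ of $\PP^2$ is not on $E_j$, so it is spanned by a vector $v_j$ with $\ell_j(v_j)=1$. Then $\ell_j'(v_j)^3=1$. Multiplying the forms $\ell'_j$ by cube roots of unity, we arrange that $\ell_1'(v_1)\neq\ell'_2(v_2)$. Let $\Pi'$ be the resulting plane. A vector in both planes has the form $(cv_1,cv_2)$ with $c\,\ell_1'(v_1)=c\,\ell_2'(v_2)$, so it is zero.
\end{proof}

\subsection{The Associated K3 Surface}

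Write a vector of $\C^6$ as $\xi+\xi'$, with $\xi$ and $\xi'$ in the cones over $\Pi$ and $\Pi'$. The equation of $Z$ becomes $G_{21}+G_{12}=0$, where the indices are the bidegrees in $(\xi,\xi')$. The lines of $Z$ meeting both planes are parametrized by
$$S=\{G_{21}=G_{12}=0\}\subset\Pi\times\Pi'.$$

\begin{prop}\label{three}
The scheme $S$ is a smooth K3 surface. There are integrally algebraic maps $\alpha\colon T_S\to T_A$ and $\alpha'\colon T_A\to T_S$ such that $\alpha'\alpha=3$. If $E_1$ and $E_2$ are not isogenous, then $\NS(S)$ has odd discriminant.
\end{prop}

\begin{proof}
The blow-up of $\PP^5$ along $\Pi\cup\Pi'$ is a $\PP^1$-bundle over $\Pi\times\Pi'$, whose fibers are the lines $[\lambda\xi+\mu\xi']$. Inside it, the smooth fourfold $\widetilde Z={\rm Bl}_{\Pi\cup\Pi'}Z$ has equation $\lambda G_{21}+\mu G_{12}=0$. A relation $\lambda\,dG_{21}+\mu\,dG_{12}=0$ at a point of $S$ would give a singular point of $\widetilde Z$. So $S$ is a smooth complete intersection of bidegrees $(2,1)$ and $(1,2)$, hence a K3 surface, and $\widetilde Z={\rm Bl}_S(\Pi\times\Pi')$.

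The cohomology of $\Pi$, $\Pi'$ and $\Sigma_j$ consists of Hodge classes. The blow-up formula therefore identifies $T_S$ with $T_{\widetilde Z}=T_Z$, and $T_A$ with $T_{{\rm Bl}_A(\Sigma_1\times\Sigma_2)}$. Both identifications reverse the sign of the pairing, and they and their inverses are integrally algebraic. Let $\alpha$ and $\alpha'$ be the maps induced by $f^*$ and $f_*$, with $f$ as in (\ref{SKmap}). Then $\alpha'\alpha=3$, and $\alpha$ multiplies the pairing by $3$.

If the curves are not isogenous, then $T_A=V$ is unimodular of rank four. The Hodge structure $T_A\otimes\Q$ is irreducible, because $h^{2,0}(A)=1$. So $\alpha$ is rationally bijective and $\alpha\alpha'=3$. The index $m$ of $\alpha(T_S)$ in $T_A$ is thus a power of $3$. From $3^4\,|{\rm disc}\,T_S|=m^2$ we see that $|{\rm disc}\,\NS(S)|=|{\rm disc}\,T_S|$ is odd.
\end{proof}

\subsection{An Explicit Computation}

\begin{prop}\label{cover}
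If $E_1$ and $E_2$ are not isogenous, then there is a rational map $S\dashrightarrow X$ of degree three.
\end{prop}

\begin{proof}
A general three-space containing $\Pi$ is given, for parameters $(t,u)$, by
$$z_1=t\lambda,\qquad z_2=\lambda,\qquad x_1=x+u\lambda,\qquad x_2=x-u\lambda .$$
It has coordinates $(x,y_1,y_2,\lambda)$. Put $m_\pm=a_1t^2\pm a_2$ and $r=b_1t^3-b_2$. On this three-space, $C_1-C_2$ is the product of $\lambda$ and the quadratic form
$$t\,y_1^2-y_2^2-6u\,x^2-m_-\,x\lambda-(2u^3+m_+u+r)\lambda^2 .$$
The determinant of this form is $tR(u)/4$, where
$$R(u)=-48u^4-24m_+u^2-24ru+m_-^2 .$$
The three-space meets $\Pi'$ in one point, which lies on the quadric. The fiber of $S\to\Pi'$ over that point consists of the two lines of the quadric passing through it, one from each ruling. So $S$ is birational to the discriminant cover
\begin{equation}\label{quartic}
w^2=tR(u).
\end{equation}
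A quartic $c_4u^4+c_2u^2+c_1u+c_0$ has invariants $I_2=12c_4c_0+c_2^2$ and $I_3=72c_4c_2c_0-27c_4c_1^2-2c_2^3$. For $R$, these are
\begin{align*}
I_2&=576\,(m_+^2-m_-^2)=2304\,a_1a_2t^2,\\
I_3&=27648\,(m_+^3+3m_+m_-^2+27r^2)=27648\,(\Delta_1t^6-54b_1b_2t^3+\Delta_2).
\end{align*}
Comparing degrees in $t$ gives $4I_2^3\neq I_3^2$. So (\ref{quartic}) is a curve of genus one over $\C(t)$. Its relatively minimal model has $K^2=0$ and is birational to $S$, hence equals $S$.

This fibration has a section. Indeed, let $F$ be the fiber class, which is primitive in $\NS(S)$. If every divisor had even degree on $F$, then $F/2$ would have order two in $\NS(S)^*/\NS(S)$, contrary to Proposition \ref{three}. So the generic fiber has a divisor of odd degree. It also has one of degree two, given by $u={\rm const}$, and hence a rational point.

Consequently (\ref{quartic}) is isomorphic to its Jacobian $y^2=x^3-27t^2I_2\,x-27t^3I_3$. Replace $x$ by $144t^2x$ and $y$ by $864t^3y$. The equation becomes
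$$y^2=4x^3-12a_1a_2\,x+54b_1b_2-\Delta_1t^3-\Delta_2t^{-3}.$$
Choose $D$ and $\kappa$ with $D^2=\Delta_1\Delta_2$ and $\kappa^3=2D$. Set $z=-\Delta_1t^3/D$, and replace $x$ by $\kappa x$ and $y$ by $\sqrt{2D}\,y$. This defines a map of degree three onto the surface (\ref{inose}), with
$$a=4a_1a_2/\kappa^2,\qquad b=-27b_1b_2/D .$$
Finally,
$$a^3=\frac{4a_1^3}{\Delta_1}\cdot\frac{4a_2^3}{\Delta_2},\qquad b^2=\frac{27b_1^2}{\Delta_1}\cdot\frac{27b_2^2}{\Delta_2}.$$
These are the relations (\ref{JJ}), so $X(a,b)\simeq X$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

Call the pair $E_1,E_2$ \textbf{general} if the curves are not isogenous and have no complex multiplication. Assume first that this holds. Then $T_A=V$ and $T_X=N$. The Hodge group ${\rm SL}_2\times{\rm SL}_2$ acts absolutely irreducibly on $V\otimes\Q$. So the Hodge morphisms $V\to N$ are the integer multiples of $\varphi$, and the Hodge morphisms $N\to V$ are the integer multiples of $\varphi^{-1}$.

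Let $\psi\colon S\dashrightarrow X$ be the map of Proposition \ref{cover}. Write $\psi_*\alpha'=k\varphi$ and $\alpha\psi^*=k'\varphi^{-1}$. Then
$$kk'=\psi_*\alpha'\alpha\psi^*=9 .$$
So $k$ is odd, and $k\varphi$ is integrally algebraic. The covering involution of $\pi$ acts trivially on $N$, so $\pi^*p_*=\pi^*\pi_*\varphi=2\varphi$ is integrally algebraic too. Hence so are $\pm\varphi$, the only Hodge isometries.

Now let $(X,i)$ be arbitrary and let $\phi\colon V\to N$ be any Hodge isometry. Let $\mathcal X\to B$ be the part of the Kuranishi family of $X$ on which $i({\rm M})$ stays of type $(1,1)$. By the local Torelli theorem, we may take $B$ to be a ball in the period domain of $N$. Isotropic vectors of $V\otimes\C$ are pure tensors. Transporting periods by $\phi^{-1}$ therefore gives deformations $E_{1,s}$ and $E_{2,s}$, for $s\in B$, along which $\phi$ remains a Hodge isometry.

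Outside a countable union of proper analytic subsets of $B$, the pair $E_{1,s},E_{2,s}$ is general. For such $s$, compose the cycle found above with the projectors defining $\mathfrak v$ and $\mathfrak n$. This shows that the class $\phi\in V\otimes N$ is a difference $c_+-c_-$ of classes of effective cycles on $W_s=E_{1,s}\times E_{2,s}\times X_s$.

For an integral class $c$, let $B_c$ be the set of $s$ such that $c$ is the class of an effective analytic cycle on $W_s$. The fibers $W_s$ carry K\"ahler forms varying continuously with $s$, so these cycles have locally bounded volume. By Bishop's compactness theorem, they form a part of the relative cycle space which is proper over $B$. Hence $B_c$ is a closed analytic subset. There are only countably many pairs $(c_+,c_-)$. By Baire's theorem, $B_{c_+}\cap B_{c_-}=B$ for some pair with $c_+-c_-=\phi$. On the projective fiber $E_1\times E_2\times X$, analytic cycles are algebraic. This proves (a).

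Part (b) follows from (a), Lemma \ref{lift} and the decomposition (\ref{dec}). \qed

\subsection{Proof of Corollary \ref{cor1}}

By Theorem \ref{main1}(b), the integral motive of $X^n$ is a sum of Tate twists of the motives $\mathfrak v^{\otimes m}$. Put $V_j=H^1(E_j,\Z)$. It suffices to show that the integral Hodge classes in $V_1^{\otimes m}\otimes V_2^{\otimes m}$ are spanned by products of divisor classes on $E_1^m\times E_2^m$.

Choose bases $e_j,f_j$ of $V_j$. If the curves are isogenous, use a cyclic isogeny, of degree $d$ say, to embed $V_2$ in $V_1$, and arrange that $e_2=e_1$ and $f_2=df_1$. By the Lefschetz $(1,1)$ theorem, the tensors
$$e_j\otimes f_j-f_j\otimes e_j\in V_j\otimes V_j$$
are divisor classes. In the isogenous case, so is
$$e_1\otimes f_2-d\,f_1\otimes e_2\in V_1\otimes V_2 .$$

Write the $2m$ tensor factors in a row, with the copies of $V_1$ first. Consider the non-crossing perfect matchings of these factors. If the curves are not isogenous, allow only matchings that pair no $V_1$ with a $V_2$. Each matching gives a product of the above divisor classes. The Hodge group is ${\rm SL}_2$ in the isogenous case and ${\rm SL}_2\times{\rm SL}_2$ otherwise. By the invariant theory of ${\rm SL}_2$, these products form a $\Q$-basis of the Hodge classes.

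Order the monomial basis lexicographically, with $e$ before $f$. The first monomial occurring in the product for a given matching has an $e$ at the left end of every arc and an $f$ at the right end. Its coefficient is $\pm1$, and it determines the matching. The products therefore span a saturated sublattice, which must be the whole lattice of integral Hodge classes. \qed

\section{K3 Surfaces of Lower Picard Rank}\label{parttwo}

In this section all motives and Chow groups have rational coefficients. A K3 surface has a decomposition $\h(X)=\mathbf 1\oplus\LL^{\oplus{\rm p}_X}\oplus\LL^2\oplus\tr(X)$, defined as in (\ref{dec}). By (K3), $\h(X)$ is finite-dimensional if and only if
\begin{equation}\label{kimura}
\sum_{\sigma\in\mathfrak S_{25}}{\rm sgn}(\sigma)\,[{\rm graph\ of\ }\sigma]=0\qquad{\rm in}\ \ \CH^*(X^{25}\times X^{25}).
\end{equation}
This relation is unaffected by extension of the ground field. In a smooth projective family, it passes from the generic or very general fiber to every fiber. This also holds over a discrete valuation ring of mixed characteristic.

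\subsection{The Kuga-Satake Correspondence}

We need two results from the literature.

\begin{theorem}[\cite{OAI}]\label{KS}
For every complex projective K3 surface $X$, the Kuga-Satake embedding $T_X\otimes\Q\hookrightarrow H^2({\rm KS}(X)\times{\rm KS}(X),\Q)$ is induced by an algebraic cycle with rational coefficients.
\end{theorem}

\begin{theorem}[Huybrechts \cite{Hu}]\label{isog}
Let $X$ and $Y$ be complex projective K3 surfaces. If $H^2(X,\Q)$ and $H^2(Y,\Q)$ are Hodge isometric, then $\h(X)\simeq\h(Y)$.
\end{theorem}

\noindent Put $P={\rm KS}(X)\times{\rm KS}(X)$, and let $\gamma\colon\tr(X)\to\h^2(P)$ be the morphism given by Theorem \ref{KS}.

\begin{lem}\label{inverse}
There is a morphism $\gamma'\colon\h^2(P)\to\tr(X)$ such that $\gamma'\gamma$ is homologically equivalent to the identity.
\end{lem}

\begin{proof}
Let $L$ be an ample class on $P$ and let $n=\dim P$. The Hodge structure $T_X\otimes\Q$ has no quotient of Tate type, so its image is $L$-primitive. By the Hodge-Riemann relations, the form $\int_Pvv'L^{n-2}$ is non-degenerate on that image. Hence $\delta=\gamma^tL^{n-2}\gamma$ acts invertibly on $T_X\otimes\Q$. By the Cayley-Hamilton theorem, the inverse is induced by a polynomial $Q(\delta)$. Take $\gamma'=Q(\delta)\gamma^tL^{n-2}$.
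\end{proof}

\subsection{The Generic Surface of Small Genus}

\begin{dfn}
An integer $g\geq2$ is \textbf{admissible} if there is a smooth projective family of polarized complex K3 surfaces of genus $g$, over an irreducible base dominating the moduli space, with the following property. If $X_K$ is the generic fiber, then every homologically trivial element of $\CH^2(X_K\times X_K)$ is zero.
\end{dfn}

\noindent Here $K$ is the function field of the base, not its algebraic closure.

\begin{lem}[Fu, Laterveer, Vial \cite{FLV}]\label{franchetta}
The integers $2,\dots,10$ and $12$ are admissible.
\end{lem}

\noindent This is the Franchetta property for relative squares, proved in \cite{FLV}. We recall the argument for $g=3$, the only case needed for ${\rm p}_X\geq4$ and for genus-one fibrations. The variety of triples $(Y,x,x')$, with $Y\subset\PP^3$ a quartic containing $x$ and $x'$, is a projective bundle over the complement of the diagonal of $\PP^3\times\PP^3$. The localization sequence then shows that $\CH^2(X_K\times X_K)$ is spanned by the diagonal and by $h_1^2$, $h_1h_2$, $h_2^2$, where $h_1,h_2$ are the two hyperplane classes. These four classes are independent in cohomology.

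\begin{prop}\label{small}
If $g$ is admissible, then (\ref{kimura}) holds for every polarized complex K3 surface of genus $g$.
\end{prop}

\begin{proof}
The geometric generic fiber $X_{\overline K}$ has Picard rank one. So the projector $\varpi$ defining $\tr(X_{\overline K})$ can be built from the diagonal and the polarization, and it is defined over $K$. As an abstract field, $\overline K$ is isomorphic to $\C$. Lemma \ref{inverse} thus gives an abelian variety $P$ over $\overline K$ and morphisms $\gamma,\gamma'$ such that $\gamma'\gamma-\varpi$ vanishes in $\ell$-adic cohomology.

These data are defined over a finite Galois extension of $K$, with group $G$. The cycle
$$\frac1{|G|}\sum_{\sigma\in G}\sigma(\gamma')\,\sigma(\gamma)\ -\ \varpi$$
descends to $K$ and is homologically trivial. It is therefore zero. This exhibits $\tr(X_{\overline K})$ as a direct summand of $\bigoplus_\sigma\h^2(\sigma P)$. By (K1), relation (\ref{kimura}) holds for $X_{\overline K}$. Since the moduli space is irreducible, the relation specializes to every polarized K3 surface of genus $g$.
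\end{proof}

\subsection{Proof of Theorem \ref{main2}}

If ${\rm p}_X\geq4$, then $(\NS(X)\otimes\Q)\oplus\langle-4\rangle$ is indefinite of rank at least five, hence isotropic by Meyer's theorem. So $\NS(X)\otimes\Q$ represents $4$. If $X$ has a genus-one fibration, then $\NS(X)\otimes\Q$ is isotropic and represents every rational number. In both cases the hypothesis holds with $g=3$.

Now let $g$ be any admissible integer such that $\NS(X)\otimes\Q$ represents $2g-2$. The quadric $\{v^2=2g-2\}\subset\NS(X)\otimes\mathbb R$ has a rational point, so its rational points are dense. It meets the ample cone, which is open. Hence $X$ has a primitive ample class $h$ with
$$h^2=(2g-2)\,c^2,\qquad c\in\Q^* .$$
In positive characteristic, $(X,h)$ lifts to a smooth projective family over a discrete valuation ring of characteristic zero \cite{De}. As (\ref{kimura}) specializes, we may assume that the ground field has characteristic zero, and then that it is $\C$. For the same reason, we may replace $(X,h)$ by a very general polarized deformation. So assume that $\NS(X)=\Z h$.

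Choose a primitive vector $e$ of square $2g-2$ in the K3 lattice $\Lambda$. Witt's theorem gives an isometry $H^2(X,\Q)\to\Lambda\otimes\Q$ sending $h/c$ to $e$. Transport the Hodge structure of $X$ to $\Lambda$. By the surjectivity of the period map, the result is the Hodge structure of a K3 surface $Y$, and $\NS(Y)=\Z e$. So $Y$ is polarized of genus $g$, and $\h(Y)$ is finite-dimensional by Proposition \ref{small}. By Theorem \ref{isog}, $\h(X)\simeq\h(Y)$. Together with Lemma \ref{franchetta}, this proves (a).

For (b), apply Lemma \ref{inverse} to the original surface $X$. By (a) and (K2), the endomorphism $\gamma'\gamma-{\rm id}$ of $\tr(X)$ is nilpotent. Hence $(\gamma'\gamma)^{-1}\gamma'$ is a left inverse of $\gamma$. \qed

\subsection{Proof of Corollary \ref{cor2}}

Yin \cite{Yi} proved that the first assertion of (a) is equivalent to the finite-dimensionality of $\h(X)$. Voisin \cite{V2} proved that it implies the second.

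For (b) we follow the argument of Geisser and Kahn (see \cite{Ka}). Let $X_0$ be defined over $\mathbb F_q$. Relation (\ref{kimura}) holds for $X_0$, and $\h(X_0)=\mathbf 1\oplus\h^2(X_0)\oplus\LL^2$. Let $F$ be the Frobenius endomorphism of $\h^2(X_0)$ and $Q$ its characteristic polynomial on cohomology. By (K2), $Q(F)$ is nilpotent. On motivic cohomology of weight $j$, Frobenius acts as $q^j$, while the roots of $Q$ have absolute value $q$. So $\h^2(X_0)$ has no motivic cohomology of weight $j\neq1$. In weight one, the rational motivic cohomology of $X_0$ reduces to ${\rm Pic}(X_0)\otimes\Q$. By Quillen's computation of $K_*(\mathbb F_q)$, the summands $\mathbf 1$ and $\LL^2$ contribute only to $K_0$. Hence $K_m(X_0)\otimes\Q=0$ for $m>0$. \qed

\section{Remaining Questions}\label{final}

One expects Theorem \ref{main2} to hold for every projective K3 surface. We have not proved this. The surfaces left out have ${\rm p}_X\leq3$ and no genus-one fibration. The proof applies to any admissible $g$. It would therefore suffice to find one admissible $g$ with $2g-2$ in each square class of positive rational numbers.

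One may also ask whether Theorem \ref{main1}(a) holds for every Shioda-Inose structure. Twice the isometry is always integrally algebraic. Our correspondence of odd degree uses the two plane cubics in an essential way, and we do not know the answer for the Jacobian of a very general curve of genus two.

\end{document}
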